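\documentclass[12pt]{article}

\usepackage{times}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=(\alph*),ref=(\alph*)}

\newcommand{\reg}{\mathsf{reg}}
\newcommand{\alg}{\mathsf{alg}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\two}{\mathbf{2}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\UU}{\mathsf{U}}

\title{\bf IMPLICATION BETWEEN MATRIX CONDITIONS IS UNDECIDABLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf R\'esum\'e.} Nous d\'emontrons qu'aucun algorithme ne d\'ecide si une condition matricielle en implique une autre, que ce soit pour les cat\'egories r\'eguli\`eres ou pour les vari\'et\'es. En particulier, l'implication entre conditions de Mal'tsev fortes lin\'eaires est ind\'ecidable. Des identit\'es de hauteur un en deux variables suffisent, et l'on peut fixer soit la pr\'emisse, soit la conclusion.

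{\bf Abstract.} We prove that no algorithm decides whether one matrix condition implies another, either for regular categories or for varieties. In particular, implication between linear strong Mal'tsev conditions is undecidable. Identities of height one in two variables suffice, and either the premise or the conclusion can be fixed.
\end{quote}

\section*{Introduction}

An \emph{extended matrix of variables}
\begin{equation}\label{equ matrix}
M=\left[\begin{array}{ccc|ccc}
x_{11}&\cdots&x_{1m}&y_{11}&\cdots&y_{1m'}\\
\vdots&&\vdots&\vdots&&\vdots\\
x_{n1}&\cdots&x_{nm}&y_{n1}&\cdots&y_{nm'}
\end{array}\right]
\end{equation}
can be read in two ways. Along its rows, it is a linear Mal'tsev condition: it asks for terms $p_j$ with $p_j(x_{i1},\dots,x_{im})=y_{ij}$, where a new variable to the right of the bar stands for a further unknown term. Along its columns, it is a closure property of $n$-ary relations: if the left columns belong to a relation, then so do the right columns, for suitable values of the new variables. Janelidze~\cite{J1,J5} showed that the two readings agree for varieties. The second one makes sense in every regular category, and it expresses the Mal'tsev property, the majority property, $r$-permutability and many other exactness properties. We write $M_1\Rightarrow_{\reg}M_2$, respectively $M_1\Rightarrow_{\alg}M_2$, if every regular category, respectively every variety, which has the property given by $M_1$ also has the one given by~$M_2$.

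A basic problem of this theory is to determine which implications hold. In the finitely complete context, where only the so-called simple matrices can be interpreted, Hoefnagel, Jacqmin and Janelidze~\cite{HJJ} solved it by an algorithm. Hoefnagel and Jacqmin~\cite{HJ} point out that no algorithm is known for $\Rightarrow_{\reg}$ or for $\Rightarrow_{\alg}$. Building on work of Opr\v{s}al~\cite{Oprsal}, they obtain one when $M_2$ describes a Mal'tsev term or, more generally, a cube term. For varieties, the problem is that of interpretability between finitely presented linear theories. It includes implication between finite sets of height one identities, the identities which govern the complexity of finite-domain constraint satisfaction problems~\cite{BOP}. That implication order is known for special families, such as undirected loop conditions~\cite{Olsak} and cyclic loop conditions~\cite{BSV}. The nearest negative results concern different problems. McNulty's undecidability theorems~\cite{McNulty} use equations with nested terms, and those of Larrauri~\cite{Larrauri} concern infinite families of identities in the polymorphisms of a pair of finite structures.

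We prove that the general algorithms sought in~\cite{HJ} do not exist. Both $\Rightarrow_{\reg}$ and $\Rightarrow_{\alg}$ are undecidable already for matrices of the form
\begin{equation}\label{equ shape}
\left[\begin{array}{ccc|ccc}
x_2&x_1&x_1&y_{11}&\cdots&y_{1m'}\\
x_1&x_2&x_1&y_{21}&\cdots&y_{2m'}\\
x_1&x_1&x_2&y_{31}&\cdots&y_{3m'}
\end{array}\right],\qquad y_{ij}\notin\{x_1,x_2\}.
\end{equation}
These describe height one identities in two variables between binary and ternary terms. Theorem~\ref{theorem premise} shows that the problem is undecidable for one explicit premise, which comes from the Mermin--Peres magic square~\cite{Mermin,Peres}. Theorem~\ref{theorem conclusion} shows that it is also undecidable for one fixed conclusion, in contrast with the conclusions treated in~\cite{HJ}. For regular categories, both theorems hold for idempotent conditions as well. Our argument does not settle the problem for simple matrices, nor for idempotent conditions in varieties.

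The right columns of~\eqref{equ shape} form a system of Boolean constraints, and such a system may be solvable by linear operators without having a Boolean solution~\cite{CM,AKS}. Operator solvability is undecidable by Slofstra's theorem~\cite{Slofstra}. Its connection with height one identities, and the composition of solutions by tensor products, appear in~\cite{ABSZ,Ciardo}. These facts do not suffice here: operators can refute an implication, but proving one requires terms built from the operations of the premise. We obtain such terms by adapting the recursive compression of nonlocal games~\cite{FJVY,JNVWY}, in particular the introspection of Natarajan and Wright~\cite{NW} and the gapless compression of Mousavi, Nezhadi and Yuen~\cite{MNY}. A similar self-reference was used earlier for tilings~\cite{DRS}. The new point is that compression can be performed by composing the operations of one fixed finite set of identities, and hence inside every variety or regular category which satisfies them. We prove the compression statements we need and use no theorem on nonlocal games.

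Section~\ref{section preliminaries} recalls matrix conditions and introduces constraint systems, their two kinds of solutions and their matrices. Section~\ref{section main} first relates these solutions to implications between matrices. It then develops the compression and applies it to a fixed premise and to a fixed conclusion.

\section{Preliminaries}\label{section preliminaries}

Varieties are finitary and one-sorted. Throughout, $\two=\{0,1\}$ and $\Bbbk$ is a field of characteristic different from~$2$. In a regular category, a regular epimorphism is called a \emph{cover}, and a morphism $U\to A$ is called an \emph{element of $A$ over $U$}. An element \emph{lies in} a subobject if it factors through it, and it keeps its name when we pass to a cover of~$U$. An element lies in the image of $f$ if and only if it has the form $f(b)$ over some cover.

\subsection*{Matrix conditions}

Let $M$ be as in~\eqref{equ matrix}, with left entries in $\{x_1,\dots,x_l\}$ and right entries in $\{x_1,\dots,x_k\}$, where $k\geqslant l$. A relation $T\rightarrowtail A^n$ in a regular category is \emph{$M$-closed} if the following holds. Whenever $x_1,\dots,x_l$ are interpreted as elements of $A$ over $U$ so that all left columns lie in~$T$, the variables $x_{l+1},\dots,x_k$ can be interpreted over a cover of $U$ so that all right columns lie in~$T$. The category \emph{has $M$-closed relations} if all its relations $T\rightarrowtail A^n$ are $M$-closed.

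Equivalently, and as the definition is phrased in~\cite{HJ}, the subobject of $A^k$ on which all columns lie in $T$ covers the subobject of $A^l$ on which the left columns do. If finite limits are computed on underlying sets and the covers are the surjections, the condition can therefore be checked on ordinary elements.

\begin{theorem}[\cite{J5}]\label{theorem terms}
A variety has $M$-closed relations exactly when it has $m$-ary terms $p_1,\dots,p_{m'}$ and $l$-ary terms $q_{l+1},\dots,q_k$ satisfying all the identities $p_j(x_{i1},\dots,x_{im})=y_{ij}$, where each $x_a$ with $a>l$ is read as $q_a(x_1,\dots,x_l)$.
\end{theorem}

\subsection*{Constraint systems}

A \emph{Boolean relation} is a non-empty subset $R\subseteq\two^3$. Its projections are denoted by $\pi_i\colon R\to\two$. We put
$$\Delta=\{000,111\},\qquad O=\{100,010,001\}.$$
A \emph{system} consists of a finite non-empty set of variables and a set of \emph{constraints} $(v_1,v_2,v_3;R)$, where $R$ is a Boolean relation and the $v_i$ are variables, possibly repeated. We abbreviate $(v,v',v';\two^3)$ to $[v,v']$. If $R$ is the graph of $h\colon\two^2\to\two$, we write the constraint $(v,v',v'';R)$ as $v''=h(v,v')$. Addition modulo $2$ is written~$\oplus$.

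Three idempotent operators on a vector space \emph{satisfy} $R$ if they commute and every triple of joint eigenvalues belongs to~$R$. An \emph{operator solution} of a system over $\Bbbk$ assigns to the variables idempotent operators on a non-zero finite-dimensional $\Bbbk$-vector space so that all constraints are satisfied. We usually denote a variable and its operator by the same letter. Thus $[v,v']$ says that $v$ and $v'$ commute, and $v''=h(v,v')$ says in addition that $v''$ is the value at $(v,v')$ of the multilinear polynomial representing~$h$. Three idempotents satisfy $O$ if and only if they are pairwise orthogonal with sum~$1$.

The second kind of solution takes values in a minion (see~\cite{BBKO} for the general notion). In this paper, a \emph{minion} is an endofunctor $F$ of the category of non-empty finite sets which sends singletons to singletons. Composites of minions are minions, and $F^s$ denotes the $s$-fold composite. Each $x\in X$ determines a \emph{constant} $\eta(x)\in F(X)$, namely the only value of $F(\{x\}\hookrightarrow X)$. If $h$ is a constant map with value~$x$, then $F(h)$ is constant with value $\eta(x)$.

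A triple $(\alpha_1,\alpha_2,\alpha_3)\in F(\two)^3$ \emph{satisfies} $R$ if there is a \emph{witness} $\gamma\in F(R)$ with $F(\pi_i)(\gamma)=\alpha_i$ for $i=1,2,3$. A \emph{solution in $F$} of a system $S$ assigns elements of $F(\two)$ to the variables so that all constraints are satisfied. We write $F\models S$ if there is one. By functoriality, for every $\alpha\in F(X)$ and every map $(h_1,h_2,h_3)\colon X\to R$,
\begin{equation}\label{equ minors}
\bigl(F(h_1)(\alpha),F(h_2)(\alpha),F(h_3)(\alpha)\bigr)\quad\text{satisfies }R.
\end{equation}
In particular, $(\eta(r_1),\eta(r_2),\eta(r_3))$ satisfies $R$ for each $r\in R$, a constraint $(v,v,v;\Delta)$ always holds, and $[v,v']$ holds as soon as one of the two values is a constant.

\subsection*{The matrix of a basic system}

A system is \emph{basic} if all its constraints have the relation~$O$, every variable occurs in a constraint, and the hypergraph formed by the constraints is connected. For a basic system~$S$, let $M_S$ be the matrix~\eqref{equ shape} whose right columns are the triples of the constraints of~$S$, the variables of $S$ being renamed $x_3,\dots,x_k$. By Theorem~\ref{theorem terms}, a variety has $M_S$-closed relations if and only if it has binary terms $q_v$ and ternary terms $p_c$ such that, for each constraint $c=(v_1,v_2,v_3;O)$,
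\begin{equation}\label{equ identities}
p_c(y,x,x)=q_{v_1}(x,y),\quad p_c(x,y,x)=q_{v_2}(x,y),\quad p_c(x,x,y)=q_{v_3}(x,y).
\end{equation}
Let $M_S^{\id}$ be $M_S$ with a fourth row all of whose entries are~$x_1$. This row adds the identities $p_c(x,x,x)=x$.

For a non-empty finite set~$X$, let $F_S(X)$ be the set of formal expressions $q_v(\xi_1,\xi_2)$ and $p_c(\xi_1,\xi_2,\xi_3)$ with $\xi_i\in X$, modulo the equivalence relation generated by the instances of~\eqref{equ identities}. Substitution makes $F_S$ a functor, and it is a minion because $S$ is connected. Moreover $F_S\models S$, with values $q_v(0,1)$ and witnesses $p_c(100,010,001)$.

Every system can be replaced by a basic one. For operator solutions, reductions of this kind are well known~\cite{AKS}.

\begin{lemma}\label{lemma flat}
From a system $S$ one can compute a basic system $S^\flat$ and a map $v\mapsto v^\flat$ from the variables of $S$ to those of $S^\flat$ such that:
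\begin{enumerate}
\item $F\models S$ implies $F\models S^\flat$, for every minion~$F$;
\item the operator solutions of $S$ are exactly the composites of $v\mapsto v^\flat$ with the operator solutions of~$S^\flat$;
\item if $(v_1,v_2,v_3;O)$ is a constraint of~$S$, then $(v_1^\flat,v_2^\flat,v_3^\flat;O)$ is one of~$S^\flat$.
\end{enumerate}
\end{lemma}

\begin{proof}
After adding constraints $(v,v,v;\Delta)$ where necessary, we may assume that each variable occurs in a constraint. For each constraint $c=(v_1,v_2,v_3;R)$, introduce variables $c_I$ for all $I\subseteq R$, and a constraint $(c_I,c_J,c_L;O)$ for each ordered partition $R=I\sqcup J\sqcup L$ into possibly empty parts. Identify $c_{\pi_i^{-1}(1)}$ with~$v_i$, and identify all the variables $c_\emptyset$ with each other. The result is $S^\flat$, and $v^\flat$ is the class of~$v$. Every variable shares a constraint with the class of the $c_\emptyset$, so $S^\flat$ is basic. Statement~(c) follows by partitioning $O$ into singletons.

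For~(a), give $c_I$ the value $F(\chi_I)(\gamma)$, where $\gamma$ is a witness for $c$ and $\chi_I\colon R\to\two$ is the characteristic function of~$I$. This respects the identifications, and it is a solution by~\eqref{equ minors}.

For~(b), an operator solution of $S$ extends to $S^\flat$ by taking for $c_I$ the sum of the joint eigenprojections of $(v_1,v_2,v_3)$ indexed by~$I$. Conversely, consider an operator solution of~$S^\flat$. The partition $(\emptyset,\emptyset,R)$ gives $c_\emptyset=0$ and $c_R=1$. The partitions $(I,R\setminus I,\emptyset)$ give $c_{R\setminus I}=1-c_I$. The remaining ones then show that, for disjoint $I$ and~$J$, the operators $c_I$ and $c_J$ are orthogonal with sum $c_{I\cup J}$. So the $c_{\{r\}}$, for $r\in R$, are orthogonal idempotents with sum~$1$, and $v_i^\flat=\sum_{r\in R}r_i\,c_{\{r\}}$. Hence $(v_1^\flat,v_2^\flat,v_3^\flat)$ satisfies~$R$.
\end{proof}

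\subsection*{Examples}

\begin{example}
Let $\top$ be the system with one variable and no constraint. It has a solution in every minion. Let $\bot$ be the system with one variable $v$ and the constraints $(v,v,v;\{000\})$ and $(v,v,v;\{111\})$. It has no operator solution.
\end{example}

\begin{example}[\cite{Mermin,Peres}]\label{example square}
The \emph{magic square} has nine variables $m_{ij}$, $1\leqslant i,j\leqslant3$, and the six constraints
\begin{gather*}
m_{i3}=m_{i1}\oplus m_{i2}\quad(i=1,2,3),\qquad m_{3j}=m_{1j}\oplus m_{2j}\quad(j=1,2),\\
m_{33}=1\oplus m_{13}\oplus m_{23}.
\end{gather*}
In an operator solution, consider the involutions $A_{ij}=1-2m_{ij}$. Computing $A_{33}$ from the last row and from the last column gives
$$A_{11}A_{21}A_{12}A_{22}=-A_{11}A_{12}A_{21}A_{22},$$
so $A_{12}$ and $A_{21}$ anticommute. There is an operator solution on $\Bbbk^2\otimes\Bbbk^2$, given by
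$$(A_{ij})=\begin{pmatrix}
1\otimes\mathsf Z&\mathsf Z\otimes1&\mathsf Z\otimes\mathsf Z\\
\mathsf X\otimes1&1\otimes\mathsf X&\mathsf X\otimes\mathsf X\\
\mathsf X\otimes\mathsf Z&\mathsf Z\otimes\mathsf X&\mathsf{XZ}\otimes\mathsf{ZX}
\end{pmatrix},\quad
\mathsf Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\mathsf X=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
We denote by $K$ the basic system obtained from the magic square by Lemma~\ref{lemma flat}, and put $z=m_{12}^\flat$ and $w=m_{21}^\flat$. Then $K$ has an operator solution over~$\Bbbk$, and $1-2z$ anticommutes with $1-2w$ in every operator solution. The matrix $M_K$ will be our fixed premise.
\end{example}

\begin{example}\label{example register}
Let $K^{(m)}$ consist of $m$ disjoint copies of~$K$, with distinguished variables $z_t,w_t$ in the $t$-th copy, and of the constraints $[v,v']$ for $v\in\{z_t,w_t\}$, $v'\in\{z_{t'},w_{t'}\}$ and $t\neq t'$. It has an operator solution on $(\Bbbk^4)^{\otimes m}$, with one copy acting on each factor.

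Consider any operator solution of $K^{(m)}$, on a space~$H$. Put $W_t=1-2w_t$, so that $z_tW_t=W_t(1-z_t)$. For $u\in\two^m$, with $t$-th bit $u(t)$, let $H_u$ be the subspace on which $z_t=u(t)$ for all~$t$. Then $H=\bigoplus_uH_u$, and the involution $W^u=\prod_tW_t^{u(t)}$ maps $H_0$ onto $H_u$. Consequently,
$$\dim H_u=2^{-m}\dim H>0.$$
By symmetry, the same holds for the joint eigenspaces of the~$w_t$.
\end{example}

\section{Main results}\label{section main}

\subsection*{From solutions to implications}

Solutions in the powers of $F_P$ will prove implications with premise $M_P$, and operator solutions will refute them.

\begin{proposition}\label{proposition positive}
Let $P$ and $S$ be basic systems such that $F_P^s\models S$ for some~$s$. Then $M_P\Rightarrow_{\reg}M_S$ and $M_P^{\id}\Rightarrow_{\reg}M_S^{\id}$.
\end{proposition}

\begin{proof}
Let $T\rightarrowtail A^n$ be a relation in a regular category with $M_P$-closed relations. Given maps $\sigma_1,\dots,\sigma_n\colon Y\to X$ between non-empty finite sets, call a family $(a_\xi)_{\xi\in X}$ of elements of $A$ over $U$ a \emph{realization} of $(\sigma_i)$ if $(a_{\sigma_1\theta},\dots,a_{\sigma_n\theta})$ lies in $T$ for every $\theta\in Y$. We claim that a realization of $(\sigma_i)$ over $U$ yields a realization of $(F_P(\sigma_i))$ over a cover of~$U$.

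We write elements of the finite powers $A^{X^3}$ and $B=A^{X^2}$ as functions on $X^3$ and~$X^2$. Let $L\rightarrowtail A^{X^3}$ be the subobject of those $p$ for which
$$\bigl(p(\sigma_i\theta_1,\sigma_i\theta_2,\sigma_i\theta_3)\bigr)_{1\leqslant i\leqslant n}\ \text{ lies in $T$ for all }\theta_1,\theta_2,\theta_3\in Y.$$
It is a finite intersection of pullbacks of~$T$. Define $\mu_1,\mu_2,\mu_3\colon A^{X^3}\to B$ by
$$(\mu_1p)(\xi,\xi')=p(\xi',\xi,\xi),\quad(\mu_2p)(\xi,\xi')=p(\xi,\xi',\xi),\quad(\mu_3p)(\xi,\xi')=p(\xi,\xi,\xi'),$$
and let $T'\rightarrowtail B^3$ be the image of $L$ under $(\mu_1,\mu_2,\mu_3)$. The three elements $\rho_j$ given by $\rho_j(\xi_1,\xi_2,\xi_3)=a_{\xi_j}$ lie in~$L$. If we put $b_1(\xi,\xi')=a_\xi$ and $b_2(\xi,\xi')=a_{\xi'}$, then $\mu_i\rho_j$ is $b_2$ for $i=j$ and $b_1$ otherwise. So the left columns of $M_P$ lie in $T'$ when $x_1,x_2$ are interpreted as $b_1,b_2$.

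Since $T'$ is $M_P$-closed, over a cover of $U$ there are elements $\hat q_v$ of $B$ such that $(\hat q_{v_1},\hat q_{v_2},\hat q_{v_3})$ lies in $T'$ for each constraint $c=(v_1,v_2,v_3;O)$ of~$P$. After finitely many further covers, there are elements $\hat p_c$ of $L$ with $\mu_i\hat p_c=\hat q_{v_i}$. These equations are~\eqref{equ identities}, so
$$q_v(\xi_1,\xi_2)\mapsto\hat q_v(\xi_1,\xi_2),\qquad p_c(\xi_1,\xi_2,\xi_3)\mapsto\hat p_c(\xi_1,\xi_2,\xi_3)$$
is a well-defined family indexed by $F_P(X)$. It is a realization, because every element of $F_P(Y)$ has the form $p_c(\theta_1,\theta_2,\theta_3)$ and $\hat p_c$ lies in~$L$. This proves the claim.

Now let $n=3$. An interpretation $x_1\mapsto a_0$, $x_2\mapsto a_1$ for which the left columns of $M_S$ lie in $T$ is a realization of the projections $\pi_i\colon O\to\two$. Applying the claim $s$ times gives a realization $(a'_\alpha)$ of $(F_P^s(\pi_i))$ over a cover. If $(\alpha_v)$ is a solution of $S$ in $F_P^s$, its witnesses show that $v\mapsto a'_{\alpha_v}$ puts all right columns of $M_S$ in~$T$. Hence $T$ is $M_S$-closed.

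For the second implication, use in the claim a fourth map $(\mu_4p)(\xi,\xi')=p(\xi,\xi,\xi)$ and the image $T'\rightarrowtail B^4$. Since $\mu_4\rho_j=b_1$, we can apply $M_P^{\id}$-closedness, and we obtain in addition $\mu_4\hat p_c=b_1$. The new realization therefore sends $\eta(\xi)$ to $a_\xi$. Now take $n=4$ and adjoin to the $\pi_i$ the constant map $O\to\two$ with value~$0$. Its image under $F_P^s$ is constant with value $\eta(0)$, and $a'_{\eta(0)}=a_0$. So the fourth entry of each right column is~$a_0$, as required.
\end{proof}

\begin{proposition}\label{proposition negative}
Let $P$ and $S$ be basic systems such that $M_P\Rightarrow_{\alg}M_S$ or $M_P^{\id}\Rightarrow_{\reg}M_S^{\id}$. If $P$ has an operator solution over~$\Bbbk$, then so has~$S$.
\end{proposition}

\begin{proof}
Let $(e_v)$ be an operator solution of $P$ on~$H$, and put $\Lambda_s=\End(H^{\otimes s})$. For a variable $v$ and a constraint $c=(v_1,v_2,v_3;O)$ of~$P$, set
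\begin{equation}\label{equ operations}
q_v(a,b)=(1-e_v)\otimes a+e_v\otimes b,\qquad p_c(a_1,a_2,a_3)=\sum_{i=1}^3e_{v_i}\otimes a_i.
\end{equation}
These are unital ring homomorphisms $\Lambda_s^2\to\Lambda_{s+1}$ and $\Lambda_s^3\to\Lambda_{s+1}$, and they satisfy~\eqref{equ identities}. For a ring~$\Lambda$, let $O(\Lambda)\subseteq\Lambda^3$ be the set of triples of pairwise orthogonal idempotents with sum~$1$.

Suppose first that $M_P\Rightarrow_{\alg}M_S$. Let $\Lambda$ be the union of the $\Lambda_s$ along the embeddings $a\mapsto a\otimes1$. The maps~\eqref{equ operations} are compatible with these embeddings, so they make $\Lambda$ an algebra in the variety defined by the identities~\eqref{equ identities} of~$P$. This variety has $M_P$-closed, and hence $M_S$-closed, relations. The relation $O(\Lambda)$ is a subalgebra of $\Lambda^3$, because the operations are unital ring homomorphisms. It contains the left columns of $M_S$ for $x_1\mapsto0$ and $x_2\mapsto1$. So the variables of $S$ have values in $\Lambda$ for which all right columns lie in $O(\Lambda)$. These finitely many values belong to one $\Lambda_s$, where they form an operator solution.

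Suppose now that $M_P^{\id}\Rightarrow_{\reg}M_S^{\id}$. This time, let $\Lambda$ be the union along the embeddings $a\mapsto1\otimes a$. Call a subset of a finite power of $\Lambda$ \emph{definable} if it is defined by an existentially quantified finite conjunction of equations in the language of unital rings. Let $\mathbb D$ be the category of definable sets and of functions with definable graphs. It has finite limits and images, computed as for sets. A surjection $f$ in $\mathbb D$ is the coequalizer of its kernel pair: if a morphism $g$ factors through $f$ as a function, the graph $\{(f(a),g(a))\}$ of the factorization is definable. Therefore $\mathbb D$ is regular and its covers are the surjections.

Let $T\subseteq A^4$ be a relation in~$\mathbb D$ which contains the left columns of $M_P^{\id}$ for $x_1\mapsto a$ and $x_2\mapsto b$. Choose $s$ so that $\Lambda_s$ contains the coordinates of $a$ and~$b$, as well as values of the quantified variables establishing these three memberships. Apply the ring homomorphism $p_c\colon\Lambda_s^3\to\Lambda_{s+1}$ coordinatewise to the three columns and to those values. Since $p_c(a,a,a)=1\otimes a=a$, we obtain
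$$\bigl(q_{v_1}(a,b),q_{v_2}(a,b),q_{v_3}(a,b),a\bigr)\in T$$
for every constraint $c$ of~$P$. Thus $\mathbb D$ has $M_P^{\id}$-closed relations. It follows that $O(\Lambda)\times\Lambda$ is $M_S^{\id}$-closed, and we conclude as in the first case.
\end{proof}

\subsection*{Compression of constraint systems}

For each Boolean relation~$R$, fix a triple $r^R\in R$. Given a variable $g$ and a constraint $c=(v_1,v_2,v_3;R)$, the \emph{guarded constraint} $g\to c$ consists of three new variables $v_1',v_2',v_3'$ and the four constraints
$$v_i'=gv_i+(1-g)r_i^R\quad(i=1,2,3),\qquad(v_1',v_2',v_3';R).$$
It has the following two properties.
\begin{enumerate}[label=(G\arabic*),ref=(G\arabic*)]
\item\label{G1} In a minion, it is satisfied by $v_i'=v_i$ if $g=\eta(1)$ and $(v_1,v_2,v_3)$ satisfies~$R$. It is satisfied by $v_i'=\eta(r_i^R)$ if $g=\eta(0)$, whatever the values of the~$v_i$. Both statements follow from~\eqref{equ minors}.
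\item\label{G2} In an operator solution, if a subspace is invariant under the $v_i$ and $g$ acts on it as~$1$, then the restrictions of the $v_i$ satisfy~$R$. Indeed, $v_i'$ agrees with $v_i$ on that subspace.
\end{enumerate}

The \emph{disjunction} $S\vee S'$ of two systems is defined as follows. Take the disjoint union of their sets of variables and two further variables $g,g'$. Impose $g'=1-g$, the constraints $[g,v]$ for all variables $v$ of $S$ and~$S'$, the guarded constraints $g\to c$ for $c$ in~$S$, and the guarded constraints $g'\to c$ for $c$ in~$S'$.

\begin{lemma}\label{lemma or}
\begin{enumerate}
\item If $F\models S$ or $F\models S'$, then $F\models S\vee S'$.
\item If $S\vee S'$ has an operator solution on~$H$, then $S$ or $S'$ has one on a subspace of~$H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a solution of $S$ in~$F$, put $g=\eta(1)$, give $g'$ and the variables of $S'$ the value $\eta(0)$, and use~\ref{G1}. The case of $S'$ is symmetric. For~(b), the image and the kernel of $g$ are invariant under the variables of $S$ and~$S'$. One of them is non-zero, and \ref{G2} applies to it.
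\end{proof}

We next replace a large system described by a circuit with a system about as large as the circuit. A \emph{$k$-circuit} $\Gamma$, for $k\geqslant1$, is a finite sequence of nodes. The first $3k$ are \emph{inputs}, divided into three blocks of length~$k$. Each later node is a \emph{gate}, labelled by a function $\two^2\to\two$ and two earlier nodes. For each Boolean relation~$R$, a node $o_R$ is distinguished. Every node $g$ has a value $g(u)\in\two$ on each input $u=(u_1,u_2,u_3)\in(\two^k)^3$.

The system $S_\Gamma$ \emph{described} by $\Gamma$ has $\two^k$ as its set of variables, and has the constraint $(u_1,u_2,u_3;R)$ exactly when $o_R(u)=1$. We call $\Gamma$ \emph{reflexive} if $S_\Gamma$ contains $(v,v,v;\Delta)$ for every $v\in\two^k$. The \emph{compressed system} $C(\Gamma)$ consists of:
\begin{enumerate}[label=(C\arabic*),ref=(C\arabic*)]
\item\label{C1} the system $K^{(3k)}$, with $z_t$ standing for the $t$-th input of~$\Gamma$;
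\item\label{C2} a variable $g$ and the constraint $g=h(g',g'')$ for each gate $g$ labelled by $h,g',g''$;
\item\label{C3} variables $y_1,y_2,y_3$, with the constraints $[y_i,z_t]$ for all~$t$, and $[y_i,w_t]$ for all $t$ outside the $i$-th block;
\item\label{C4} the guarded constraint $o_R\to(y_1,y_2,y_3;R)$ for each Boolean relation~$R$.
\end{enumerate}
Informally, the $z_t$ select three variables of $S_\Gamma$, and $y_i$ is the value of the $i$-th one.

\begin{proposition}\label{proposition compression}
Let $\Gamma$ be a reflexive $k$-circuit.
\begin{enumerate}
\item If $F$ and $G$ are minions with $F\models K$ and $G\models S_\Gamma$, then $F^{3k}G\models C(\Gamma)$.
\item If $C(\Gamma)$ has an operator solution of dimension $d$ over~$\Bbbk$, then $S_\Gamma$ has one of dimension $d/8^k$ over~$\Bbbk$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Put $m=3k$. For a minion $F'$ and elements $\alpha\in F(X)$ and $\alpha'\in F'(X')$, let $\alpha\otimes\alpha'\in FF'(X\times X')$ be $F(\iota)(\alpha)$, where $\iota(\xi)$ is the image of $\alpha'$ under $F'(\xi'\mapsto(\xi,\xi'))$. This is natural in $X$ and~$X'$. By iteration, a list $\bar\alpha=(\alpha_1,\dots,\alpha_m)$ with $\alpha_t\in F(X_t)$ gives an element $\alpha_1\otimes\dots\otimes\alpha_m$ of $F^m(\prod_tX_t)$, natural in each~$X_t$. For a map $\varphi\colon\prod_tX_t\to G(Y)$, put
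$$\langle\bar\alpha\mid\varphi\rangle=F^m(\varphi)(\alpha_1\otimes\dots\otimes\alpha_m)\in F^mG(Y).$$
One may picture a term with the operation $\alpha_t$ at every node of level $t$ and the values of $\varphi$ at the leaves. We use two rules.
\begin{enumerate}[label=(R\arabic*),ref=(R\arabic*)]
\item\label{R1} If maps $\varphi_1,\varphi_2,\varphi_3\colon\prod_tX_t\to G(\two)$ satisfy $R$ pointwise, then the three elements $\langle\bar\alpha\mid\varphi_i\rangle$ satisfy~$R$. Indeed, a choice of pointwise witnesses is a map $\psi$ into $G(R)$, and $\langle\bar\alpha\mid\psi\rangle$ is a witness.
\item\label{R2} For maps $h_t\colon X_t\to X_t'$ and $\varphi\colon\prod_tX_t'\to G(Y)$, naturality gives
$$\bigl\langle\bar\alpha\bigm|\varphi\circ\textstyle\prod_th_t\bigr\rangle=\bigl\langle(F(h_t)(\alpha_t))_t\bigm|\varphi\bigr\rangle.$$
Since $F$ preserves singletons, it follows that $X_t$ and $\alpha_t$ can be changed freely at any position on which the map after the bar does not depend.
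\end{enumerate}

Let $(\kappa_v)$ be a solution of $K$ in~$F$, and $(\beta_v)_{v\in\two^k}$ a solution of $S_\Gamma$ in~$G$. Let $\bar\zeta=(\kappa_z,\dots,\kappa_z)$, and let $\bar\zeta[t:\alpha]$ be this list with its $t$-th entry replaced by~$\alpha$. To the $t$-th copy of a variable $v$ of~$K$, assign
$$\bigl\langle\bar\zeta[t:\kappa_v]\bigm|u\mapsto\eta(u(t))\bigr\rangle.$$
To every other variable $v$ of $C(\Gamma)$, assign $\langle\bar\zeta\mid\varphi_v\rangle$, where
$$\varphi_g(u)=\eta(g(u)),\qquad\varphi_{y_i}(u)=\beta_{u_i},\qquad
\varphi_{y'_{i,R}}(u)=\begin{cases}\beta_{u_i}&\text{if }o_R(u)=1,\\ \eta(r_i^R)&\text{if }o_R(u)=0.\end{cases}$$
Here $g$ is a gate and the $y'_{i,R}$ are the new variables of~\ref{C4}. Note that the formula for gates also gives the values assigned to the inputs~$z_t$.

Consider a constraint in the $t$-th copy of~$K$, and let $\gamma\in F(O)$ be its witness for $(\kappa_v)$. By~\ref{R2}, the values of its three variables are
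$$\bigl\langle\bar\zeta[t:\gamma]\bigm|(\xi_1,\dots,\xi_m)\mapsto\eta(\pi_i\xi_t)\bigr\rangle\qquad(i=1,2,3),$$
and they satisfy $O$ by~\ref{R1}. Next, consider a constraint $[v,v']$ between two copies of~$K$, or a constraint $[y_i,w_t]$. The two maps involved depend on disjoint sets of positions, so by~\ref{R2} both values can be written with the same list~$\bar\alpha$. At least one of the maps takes only constants as values. The constraint therefore holds pointwise, and \ref{R1} applies. All remaining constraints involve only values of the form $\langle\bar\zeta\mid\varphi\rangle$. They hold pointwise, by~\eqref{equ minors} for \ref{C2} and $[y_i,z_t]$, and by~\ref{G1} for~\ref{C4}. So \ref{R1} applies again.

(b) Take an operator solution on $H$ and use the notation of Example~\ref{example register}. By~\ref{C2} and induction along the circuit, each node $g$ acts on $H_u$ as the scalar $g(u)$. By~\ref{C3}, each $H_u$ is invariant under~$y_i$. So $W^uy_iW^u$ restricts to an idempotent operator on $H_0$. As $y_i$ commutes with the $W_t$ outside the $i$-th block, this operator depends only on $i$ and~$u_i$. Call it $y_i(u_i)$.

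If $o_R(u)=1$, the restrictions of $y_1,y_2,y_3$ to $H_u$ satisfy $R$ by~\ref{G2}. Conjugating by $W^u$, we see that $(y_1(u_1),y_2(u_2),y_3(u_3))$ satisfies~$R$. For $R=\Delta$, reflexivity gives $y_1(v)=y_2(v)=y_3(v)$ for all $v\in\two^k$. Hence $v\mapsto y_1(v)$ is an operator solution of $S_\Gamma$ on $H_0$, which has dimension $d/8^k$.
\end{proof}

By applying the compression to its own description, we can make a single system play the role of an infinite disjunction.

\begin{proposition}\label{proposition recursion}
Let $(D_n)_{n\geqslant1}$ be a sequence of systems such that $D_n$ can be computed in time polynomial in~$n$. There are an integer $n_0$ and a computable sequence of basic systems $(S_n)_{n\geqslant n_0}$ such that, for each $n\geqslant n_0$:
\begin{enumerate}
\item if $F$ is a minion with $F\models K$ and $F\models D_{2^jn}$ for some $j\geqslant0$, then $F^s\models S_n$ for some~$s$;
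\item for every field $\Bbbk$ of characteristic different from~$2$, if $S_n$ has an operator solution over~$\Bbbk$, then so has $D_{2^jn}$ for some $j\geqslant0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use deterministic Turing machines with a single one-way infinite tape, and write $\ulcorner\TT\urcorner$ for the binary code of a machine~$\TT$. Index the first $255$ tape cells by the $255$ Boolean relations. Put $\tau(k)=2^{\lfloor\sqrt k\rfloor}$. In the next three paragraphs, constants, polynomials and the meaning of `large' may depend on~$\TT$.

For large~$k$, let $\Gamma(\TT,k)$ be the usual tableau circuit which runs $\TT$ for $\tau(k)$ steps on the word $\ulcorner\TT\urcorner\#u_1u_2u_3$, where the $u_i\in\two^k$ are the inputs. Its node $o_R$ tells whether cell $R$ finally contains the symbol~$1$. Explicitly, the circuit has a group of gates of bounded size for each pair $0\leqslant a,b\leqslant\tau(k)$. This group computes the symbol in cell $b$ at time~$a$, together with the state if the head is there. For $a=0$, it uses constants and at most one input. For $a>0$, it applies a fixed rule to the groups $(a-1,b')$ with $|b'-b|\leqslant1$, a halting configuration being repeated. Boundedly many further gates compute the~$o_R$. From $a$ and $b$ in binary and the number of a gate within its group, one can thus find the label of that gate in time polynomial in~$k$.

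For large~$n$, define
$$Q(\TT,n)=D_n\vee C(\Gamma(\TT,2n)).$$
A variable of $D_n$ or of $C(\Gamma(\TT,2n))$ is specified by its kind and by boundedly many integers, each at most $\tau(2n)$ or polynomially bounded in~$n$. Apart from $g$ and~$g'$, a variable added by the disjunction is specified by three such variables, a Boolean relation and an index in $\{1,2,3\}$. Encoding these data in a fixed way gives the variables of $Q(\TT,n)$ binary names of length $O(\sqrt n)$. For large~$n$, we pad each name with $10\cdots0$ to length exactly~$n$. Let $Q^+(\TT,n)$ be the system on the set of variables $\two^n$ which has the constraints of $Q(\TT,n)$ and all the constraints $(v,v,v;\Delta)$. Unused variables can be given a constant value, so $Q(\TT,n)$ and $Q^+(\TT,n)$ have solutions in the same minions and on the same vector spaces.

Whether $(u_1,u_2,u_3;R)$ is a constraint of $Q^+(\TT,n)$ can be decided in time polynomial in~$n$. Indeed, after decoding the three words, each of the finitely many kinds of constraints in \ref{C1}--\ref{C4} and in the disjunction is recognized by comparing indices, finding the label of a gate, or consulting $K$ or~$D_n$. This procedure is uniform in~$\TT$. So there is one machine $\UU$ with the following property. For every $\TT$ and all large~$n$, on input $\ulcorner\TT\urcorner\#u_1u_2u_3$ with $u_i\in\two^n$, it halts in time polynomial in~$n$, leaving $1$ in cell $R$ exactly when $(u_1,u_2,u_3;R)$ is a constraint of $Q^+(\TT,n)$.

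Now take $\TT=\UU$. Since $\tau$ eventually exceeds every polynomial, there is an $n_0$ such that, for all $n\geqslant n_0$, the above objects are defined and $\Gamma(\UU,n)$ simulates the whole computation of~$\UU$. This means that
\begin{equation}\label{equ fixed point}
S_{\Gamma(\UU,n)}=Q^+(\UU,n)\qquad(n\geqslant n_0).
\end{equation}
In particular, these circuits are reflexive. Put $Q_n=Q(\UU,n)$ and $S_n=Q_n^\flat$. This sequence is computable, and by Lemma~\ref{lemma flat} it suffices to prove (a) and (b) for~$Q_n$.

Let $F\models K$. By~\eqref{equ fixed point}, Proposition~\ref{proposition compression}(a) and Lemma~\ref{lemma or}(a), we have
$$F^s\models Q_{2n}\quad\Longrightarrow\quad F^{6n+s}\models Q_n\qquad(n\geqslant n_0).$$
If $F\models D_{2^jn}$, then $F\models Q_{2^jn}$ by Lemma~\ref{lemma or}(a), and $j$ applications of this implication prove~(a).

Finally, suppose that $Q_n$ has an operator solution of dimension~$d$. By Lemma~\ref{lemma or}(b), either $D_n$ has an operator solution, or $C(\Gamma(\UU,2n))$ has one of dimension at most~$d$. In the second case, Proposition~\ref{proposition compression}(b) and~\eqref{equ fixed point} give an operator solution of $Q_{2n}$ of dimension less than~$d$. Statement~(b) follows by induction on~$d$, for all $n\geqslant n_0$ simultaneously.
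\end{proof}

\subsection*{Results for a fixed premise}

Recall that $K$ is the basic system obtained from the magic square in Example~\ref{example square}.

\begin{theorem}\label{theorem premise}
Let $E\subseteq\mathbb N$ be recursively enumerable. There is a computable sequence of basic systems $(N_i)_{i\in\mathbb N}$ such that, for each~$i$, the following are equivalent:
\begin{enumerate}
\item $i\in E$;
\item $M_K\Rightarrow_{\reg}M_{N_i}$;
\item $M_K\Rightarrow_{\alg}M_{N_i}$;
\item $M_K^{\id}\Rightarrow_{\reg}M_{N_i}^{\id}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a machine which halts exactly on the inputs in~$E$. For $n=2^j3^in'$ with $n'$ prime to~$6$, let $D_n$ be $\top$ if this machine halts on $i$ within $j$ steps, and $\bot$ otherwise. Since $i,j\leqslant\log_2n$, Proposition~\ref{proposition recursion} applies. Fix $n'\geqslant n_0$ prime to $6$ and put $N_i=S_{3^in'}$.

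If $i\in E$, then $D_{2^j3^in'}=\top$ for some~$j$. As $F_K\models K$, Proposition~\ref{proposition recursion}(a) gives $F_K^s\models N_i$ for some~$s$. Proposition~\ref{proposition positive} then gives (b) and~(d). Since varieties are regular categories, (b) implies~(c).

Suppose that (c) or (d) holds. The system $K$ has an operator solution over~$\mathbb Q$, so $N_i$ has one by Proposition~\ref{proposition negative}. By Proposition~\ref{proposition recursion}(b), some $D_{2^j3^in'}$ has an operator solution. This system is not~$\bot$, and hence $i\in E$.
\end{proof}

Taking for $E$ the halting set, we obtain the following two corollaries.

\begin{corollary}
Let $\mathcal C$ be any collection of regular categories which contains all varieties. No algorithm decides, for a matrix $M$ of the form~\eqref{equ shape}, whether every category in $\mathcal C$ with $M_K$-closed relations has $M$-closed relations. In particular, $\Rightarrow_{\reg}$ and $\Rightarrow_{\alg}$ are undecidable.
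\end{corollary}

\begin{proof}
For $M=M_{N_i}$, the statement in question follows from condition~(b) of Theorem~\ref{theorem premise} and implies condition~(c).
\end{proof}

\begin{corollary}
Implication and equivalence of linear strong Mal'tsev conditions are both $\Sigma^0_1$-complete. This holds already for finite sets of height one identities in two variables whose operation symbols have arity at most three.
\end{corollary}

\begin{proof}
A condition $\Phi$ implies a condition $\Psi$ if and only if the variety presented by $\Phi$ has terms satisfying~$\Psi$. One can search for such terms together with equational proofs, so both problems are recursively enumerable. Implication is $\Sigma^0_1$-hard by Theorem~\ref{theorem premise} and~\eqref{equ identities}. So is equivalence, since $\Phi$ implies $\Psi$ exactly when $\Phi$ is equivalent to the union of $\Phi$ and $\Psi$ taken over disjoint signatures.
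\end{proof}

\subsection*{Results for a fixed conclusion}

To fix the conclusion instead, we need infinitely many premises which operator solutions can tell apart. We distinguish them by the characteristic of the field.

For $q\geqslant1$, define a system $B_q$ as follows. Start from $K^{(q+2)}$, with its copies numbered $0,\dots,q+1$. Write $e_1=z_1$ and $f_1=w_1$, and add variables $e_t,f_t$ with the constraints
$$e_t=e_{t-1}z_t,\qquad f_t=f_{t-1}w_t\qquad(2\leqslant t\leqslant q+1).$$
Write $e=e_{q+1}$ and $f=f_{q+1}$. Finally, add variables $y,h$ with the constraints
$$y=w_0\oplus e,\qquad[h,y],\qquad\bigl(f,z_0,h;\ \two^3\setminus\{101,110\}\bigr).$$
For operators, the last constraint says that $f$, $z_0$ and $h$ commute and that $fh=fz_0$.

\begin{lemma}\label{lemma characteristic}
The system $B_q$ has an operator solution over $\Bbbk$ if and only if $2^q=1$ in~$\Bbbk$.
\end{lemma}

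\begin{proof}
Operator solutions of $K^{(q+2)}$ exist, and each one extends uniquely to a solution of the constraints not involving~$h$, with $e=z_1\cdots z_{q+1}$ and $f=w_1\cdots w_{q+1}$. Fix such a solution. We show that a suitable $h$ exists if and only if $\lambda=1-2^{-q}$ vanishes.

Put $A=1-2e$ and $Y=1-2y=W_0A$. The operators $z_0$ and $W_0$ commute with $A$ and~$f$, and $f\neq0$ by Example~\ref{example register}. Anticommutation gives $(1-2z_t)w_t=(1-w_t)(1-2z_t)$. Multiplying on the left by $w_t$, we get $w_tz_tw_t=w_t/2$. Hence $fef=2^{-(q+1)}f$, and so
$$fAf=\lambda f,\qquad fYf=\lambda W_0f.$$

If $h$ exists, then $hY=Yh$ and $fh=hf=z_0f$. Therefore
$$0=f(hY-Yh)f=\lambda(z_0W_0-W_0z_0)f=\lambda W_0(1-2z_0)f.$$
Since $W_0(1-2z_0)$ is invertible and $f\neq0$, we get $\lambda=0$.

Conversely, if $\lambda=0$, put $h=z_0f+(1-z_0)AfA$. This is an idempotent commuting with~$z_0$, and $fAf=0$ gives $fh=hf=z_0f$. Conjugation by the involution $Y$ exchanges the two summands of~$h$, so $h$ commutes with~$y$.
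\end{proof}

Let $q_0<q_1<\cdots$ be the prime numbers, and put $P_i=B_{q_i}^\flat$.

\begin{theorem}\label{theorem conclusion}
Let $E\subseteq\mathbb N$ be recursively enumerable. There is a basic system $N$ such that, for each $i\in\mathbb N$, the following are equivalent:
\begin{enumerate}
\item $i\in E$;
\item $M_{P_i}\Rightarrow_{\reg}M_N$;
\item $M_{P_i}\Rightarrow_{\alg}M_N$;
\item $M_{P_i}^{\id}\Rightarrow_{\reg}M_N^{\id}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a machine which halts exactly on the inputs in~$E$. Write $n=2^jn'$ with $n'$ odd. If $j=2^i(2t+1)$ and the machine halts on $i$ within $t$ steps, let $D_n=P_i$. In all other cases, let $D_n=\bot$. Since $2^i\leqslant\log_2n$ in the first case, $D_n$ can be computed in time polynomial in~$n$. Apply Proposition~\ref{proposition recursion}, fix an odd $n\geqslant n_0$ and put $N=S_n$. Apart from~$\bot$, the systems $D_{2^jn}$ are exactly the $P_i$ with $i\in E$.

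Let $i\in E$. We have $F_{P_i}\models P_i$. Since $B_{q_i}$ contains a copy of the basic system~$K$, Lemma~\ref{lemma flat}(c) shows that also $F_{P_i}\models K$. By Proposition~\ref{proposition recursion}(a), some power of $F_{P_i}$ has a solution of~$N$. Proposition~\ref{proposition positive} gives (b) and~(d), and (b) implies~(c).

Suppose that (c) or (d) holds. Let $\ell$ be a prime divisor of $2^{q_i}-1$. Then $\ell$ is odd and $2$ has multiplicative order $q_i$ in $\mathbb F_\ell$. By Lemmas~\ref{lemma characteristic} and~\ref{lemma flat}, the system $P_i$ has an operator solution over $\mathbb F_\ell$. By Proposition~\ref{proposition negative}, so has~$N$, and by Proposition~\ref{proposition recursion}(b), so has $P_{i'}$ for some $i'\in E$. The same two lemmas give $2^{q_{i'}}=1$ in $\mathbb F_\ell$. Thus $q_i$ divides the prime $q_{i'}$, and $i=i'\in E$.
\end{proof}

With $E$ the halting set, this shows that the algorithm of~\cite{HJ} for the Mal'tsev property has no counterpart for an arbitrary fixed conclusion.

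\begin{corollary}
There is a matrix $M_0$ of the form~\eqref{equ shape} such that, for matrices $M$ of the form~\eqref{equ shape}, neither $M\Rightarrow_{\reg}M_0$ nor $M\Rightarrow_{\alg}M_0$ is decidable.
\end{corollary}

\begin{thebibliography}{99}\small

\bibitem{ABSZ} S.~Abramsky, R.~S.~Barbosa, N.~de~Silva and O.~Zapata, The quantum monad on relational structures, \emph{Proceedings of MFCS} (2017).

\bibitem{AKS} A.~Atserias, P.~G.~Kolaitis and S.~Severini, Generalized satisfiability problems via operator assignments, arXiv:1704.01736.

\bibitem{BBKO} L.~Barto, J.~Bul\'{\i}n, A.~Krokhin and J.~Opr\v{s}al, Algebraic approach to promise constraint satisfaction, \emph{J. ACM} \textbf{68} (2021).

\bibitem{BOP} L.~Barto, J.~Opr\v{s}al and M.~Pinsker, The wonderland of reflections, \emph{Israel J. Math.} \textbf{223} (2018), 363--398.

\bibitem{BSV} M.~Bodirsky, F.~Starke and A.~Vucaj, Smooth digraphs modulo primitive positive constructability and cyclic loop conditions, arXiv:1906.05699.

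\bibitem{Ciardo} L.~Ciardo, Quantum advantage and CSP complexity, arXiv:2404.13186.

\bibitem{CM} R.~Cleve and R.~Mittal, Characterization of binary constraint system games, \emph{Proceedings of ICALP} (2014).

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} \textbf{78} (2012), 731--764.

\bibitem{FJVY} J.~Fitzsimons, Z.~Ji, T.~Vidick and H.~Yuen, Quantum proof systems for iterated exponential time, and beyond, \emph{Proceedings of STOC} (2019).

\bibitem{HJ} M.~Hoefnagel and P.-A.~Jacqmin, When a matrix condition implies the Mal'tsev property, arXiv:2208.09516.

\bibitem{HJJ} M.~Hoefnagel, P.-A.~Jacqmin and Z.~Janelidze, The matrix taxonomy of finitely complete categories, arXiv:2010.16226.

\bibitem{J1} Z.~Janelidze, Closedness properties of internal relations I: a unified approach to Mal'tsev, unital and subtractive categories, \emph{Theory Appl. Categ.} \textbf{16} (2006), 236--261.

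\bibitem{J5} Z.~Janelidze, Closedness properties of internal relations V: linear Mal'tsev conditions, \emph{Algebra Universalis} \textbf{58} (2008), 105--117.

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen, $\mathsf{MIP}^*=\mathsf{RE}$, arXiv:2001.04383.

\bibitem{Larrauri} A.~Larrauri, Ineffectiveness for search and undecidability of PCSP meta-problems, arXiv:2504.04639.

\bibitem{McNulty} G.~F.~McNulty, Undecidable properties of finite sets of equations, \emph{J. Symbolic Logic} \textbf{41} (1976), 589--604.

\bibitem{Mermin} N.~D.~Mermin, Simple unified form for the major no-hidden-variables theorems, \emph{Phys. Rev. Lett.} \textbf{65} (1990), 3373--3376.

\bibitem{MNY} H.~Mousavi, S.~S.~Nezhadi and H.~Yuen, Nonlocal games, compression theorems, and the arithmetical hierarchy, arXiv:2110.04651.

\bibitem{NW} A.~Natarajan and J.~Wright, $\mathsf{NEEXP}\subseteq\mathsf{MIP}^*$, \emph{Proceedings of FOCS} (2019).

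\bibitem{Olsak} M.~Ol\v{s}\'ak, Loop conditions, arXiv:1701.00260.

\bibitem{Oprsal} J.~Opr\v{s}al, Taylor's modularity conjecture and related problems for idempotent varieties, arXiv:1602.08639.

\bibitem{Peres} A.~Peres, Incompatible results of quantum measurements, \emph{Phys. Lett. A} \textbf{151} (1990), 107--108.

\bibitem{Slofstra} W.~Slofstra, The set of quantum correlations is not closed, \emph{Forum Math. Pi} \textbf{7} (2019), e1.

\end{thebibliography}

\end{document}
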